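\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\def\Y{{\mathcal Y}}
\def\Z{{\mathcal Z}}
\def\FP{{\mathrm{FP}}_\infty}
\def\mesh{\operatorname{mesh}}
\def\hmul{\text{-}\operatorname{mult}}
\def\asdim{\operatorname{asdim}}
\def\id{\operatorname{id}}
\def\cd{\operatorname{cd}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}

\begin{document}
\baselineskip=17pt

\title[Finiteness theorems in a large scale]
{Finiteness theorems in a large scale: decomposition complexity and Thompson's group}
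\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By Kropholler's finiteness theorem, a hierarchically decomposable group of type $\FP$
has finite rational cohomological dimension.
We prove theorems of this kind in which decompositions of metric spaces take the place of group actions.
First, a group of type $\FP$ with straight finite decomposition complexity
has finite cohomological dimension in a coarse sense.
It follows that Thompson's group $F$ has neither finite decomposition complexity
(ordinary, weak, or straight) nor asymptotic property C.
Second, a group of type $\FP$ has finite decomposition complexity
if and only if its asymptotic dimension is finite.
Both theorems hold for a class of metric spaces that also contains
all CAT(0) spaces and all geodesic hyperbolic spaces.
\end{abstract}

\maketitle

\section{Introduction}

We start from two classical theorems on cohomological dimension.

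\begin{theorem}[Kropholler's finiteness theorem \cite{Kr}]\label{Kropholler}
Let $G$ be a group of type $\FP$ which is hierarchically decomposable,
for instance linear or elementary amenable.
Then the rational cohomological dimension of $G$ is finite.
\end{theorem}

\begin{theorem}[Alexandroff's coincidence theorem]\label{Alexandroff}
If a compact metrizable space has finite covering dimension,
then this dimension equals its integral cohomological dimension.
\end{theorem}

Thompson's group $F$ shows that some decomposability is needed in Theorem \ref{Kropholler}.
K. Brown and R. Geoghegan \cite{BG} proved that $F$ is of type $\FP$,
although it contains $\ZZ^n$ for every $n$.

Large scale dimension theory has its own notions of decomposability.
A. Dranishnikov \cite{Dr1} defined asymptotic property C.
E. Guentner, R. Tessera, and G. Yu \cite{GTY1, GTY2} defined finite decomposition complexity (FDC)
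and its weak form, applied FDC to topological rigidity,
and established it for all countable linear groups and all countable elementary amenable groups.
Dranishnikov and M. Zarichnyi \cite{DZ} defined straight FDC,
which follows both from FDC and from asymptotic property C, and which implies Yu's property A.
Each of these properties generalizes finite asymptotic dimension.
T. Miyata and \v Z. Virk \cite{MV} showed that coarsely finite-to-one maps preserve finite asymptotic dimension,
and J. Dydak and Virk \cite{DV} did the same for asymptotic property C and straight FDC.

To our knowledge, it has remained open whether $F$ has any of these four properties.
Y. Wu and X. Chen \cite{WC} proved that FDC fails for the word metric of the standard \emph{infinite} generating set.
That metric is not proper, and their result does not decide the question for the finitely generated group $F$.
Free abelian subgroups of unbounded rank are no obstruction by themselves, since $\ZZ\wr\ZZ$ has FDC.

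We settle this question by proving a large scale counterpart of Theorem \ref{Kropholler}.
It is phrased in terms of two conditions on a metric space, (S) and (D)${}_n$ (see Section 3).
Condition (S) says that the simplices of each dimension can be subdivided to a fixed size.
It holds for groups of type $\FP$, CAT(0) spaces, and geodesic hyperbolic spaces.
Condition (D)${}_n$ says that the coarse cohomological dimension is at most $n$.

For straight FDC we prove the following.

\begin{theorem}\label{main-1}
Let $X$ be a metric space with property {\rm (S)}, for instance a group of type $\FP$.
If $X$ has straight FDC or weak FDC, then $X$ has property {\rm (D)}${}_n$ for some $n$.
In particular, $\ZZ^{n+1}$ does not coarsely embed in $X$.
\end{theorem}

\begin{theorem}\label{main-2}
Thompson's group $F$, with the word metric of a finite generating set,
has none of the following properties: FDC, weak FDC, straight FDC, asymptotic property C.
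\end{theorem}

For FDC and weak FDC we obtain a complete characterization.
No bound on the cohomological dimension is assumed, and torsion is allowed.

\begin{theorem}\label{main-3}
Let $X$ be a metric space with property {\rm (S)}, for instance a group of type $\FP$.
Then
$$X \text{ has FDC}\iff X \text{ has weak FDC}\iff \asdim X<\infty .$$
\end{theorem}

The main tool for Theorem \ref{main-1} is the notion of a $d$-chain structure for a cover (Section 4).
A decomposition at scale $R$ bounds multiplicities at that scale only.
Under condition (S), however, it yields a chain map that vanishes in high degrees and is defined at all scales.
Such chain maps pass from each decomposition to the next.
The model for this argument is the theory of sets of infinite codimension
of R. Daverman and J. Walsh \cite{DW}; see also \cite{BCK}.

Theorem \ref{main-3} follows from Theorem \ref{main-1} and a large scale form of Theorem \ref{Alexandroff}.
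A theorem of the latter kind, for a cohomology theory built on bounded cochains,
is due to Dranishnikov \cite{Dr2}.
Section 6 follows his idea of using bounded obstruction cochains,
and gives a full proof of the version that we need.

We write $\NN$ for the nonnegative integers.
For a subset $A$ of a metric space, $N(A,r)$ is the union of the closed balls of radius $r$ centered in $A$.
Countable groups carry proper left-invariant metrics.
A group $G$ is of type $\FP$ if $\ZZ$ has a resolution by finitely generated free $\ZZ G$-modules.

\section{Asymptotic dimension, decomposition complexity, and asymptotic property C}

This section fixes the terminology. Our sources are \cite{Dr1}, \cite{DZ}, \cite{GTY2}, and \cite{MV}.

Let $X$ be a metric space.
By a family we mean an indexed family of nonempty subsets of $X$.
For a family $\U$, the supremum of the diameters of its members is denoted by $\mesh(\U)$,
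and $\U$ is uniformly bounded if this is finite.
We write $r\hmul(\U)\leq m$ if every set of diameter at most $r$ meets at most $m$ members of $\U$.
We call $\U$ $r$-disjoint if points of distinct members are more than $r$ apart.
A union of $m$ families that are $r$-disjoint thus has $r$-multiplicity at most $m$.

For a family $\Y$ we write $\asdim\Y\leq k$ if for every $r$ there is $B<\infty$
such that each $Y\in\Y$ has a cover $\U$ with $\mesh(\U)\leq B$ and $r\hmul(\U)\leq k+1$.
For $\Y=\{X\}$ this is the usual asymptotic dimension of $X$ (see \cite[Section 2]{MV}).

A family $\Y$ is \emph{$(m,r)$-decomposable} over a family $\Z$
if each $Y\in\Y$ is the union of the members of $m$ subfamilies of $\Z$, each of which is $r$-disjoint.

\begin{definition}\rm
\begin{enumerate}
\item
Let $\mathfrak W$ be the smallest class of families that contains the uniformly bounded ones
and obeys the following rule:
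if there is $m$ such that, for every $r$, $\Y$ is $(m,r)$-decomposable over some family in $\mathfrak W$,
then $\Y\in\mathfrak W$.
The space $X$ has \emph{weak FDC} if $\{X\}\in\mathfrak W$.
\item
\emph{FDC} is defined in the same way, with $m=2$ in the rule.
\item
$X$ has \emph{straight FDC} if for every sequence $R_1<R_2<\cdots$ there are families
$\Y_0=\{X\},\Y_1,\ldots,\Y_\ell$ such that $\Y_{i-1}$ is $(2,R_i)$-decomposable over $\Y_i$ for each $i$,
and $\Y_\ell$ is uniformly bounded.
\item
$X$ has \emph{asymptotic property C} if for every sequence $R_1<R_2<\cdots$ there are uniformly bounded families
$\U_1,\ldots,\U_\ell$ that together cover $X$, with $\U_i$ being $R_i$-disjoint.
\end{enumerate}
\end{definition}

We use the following facts from \cite{Dr1}, \cite{DZ}, and \cite{GTY2}.
Finite asymptotic dimension implies FDC, and FDC implies weak FDC.
Asymptotic property C implies straight FDC.
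Each of the four properties passes from $X$ to any space that coarsely embeds in $X$.

A partition of unity for a cover $\V$ of $Y$ assigns to each $y\in Y$
a finitely supported probability vector $u(y)=(u_V(y))_{V\in\V}$ with $u_V(y)=0$ for $y\notin V$.
All norms in this paper are $\ell^1$-norms.

\begin{proposition}\label{partition}
Suppose $\asdim\Y\leq k$.
For all $r,\delta>0$ there is $B<\infty$ such that each $Y\in\Y$ has a cover $\V$
with $\mesh(\V)\leq B$ and $r\hmul(\V)\leq k+1$ which admits a $\delta$-Lipschitz partition of unity.
\end{proposition}

\begin{proof}
Put $t=4(k+1)/\delta$.
Take a cover $\U$ of $Y$ with $(r+2t)\hmul(\U)\leq k+1$ and with mesh bounded independently of $Y$.
The sets $N(U,t)\cap Y$, for $U\in\U$, form a cover of $r$-multiplicity at most $k+1$.
The vector $v(y)$ with coordinates $\max\{0,t-d(y,U)\}$ has at most $k+1$ nonzero entries, and $\|v(y)\|\geq t$.
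So $v$ is $2(k+1)$-Lipschitz, and $v/\|v\|$ is $\delta$-Lipschitz.
\end{proof}

\section{Controlled chain maps: properties (S) and (D)${}_n$}

A $q$-simplex of $X$ is a tuple $\tau=(x_0,\ldots,x_q)$ of points of $X$.
Its diameter is that of its vertex set $|\tau|=\{x_0,\ldots,x_q\}$.
Let $C_q(X)$ be the free abelian group on the $q$-simplices, with the usual boundary $\partial$
and the usual augmentation $C_0(X)\to\ZZ$.
The simplices of diameter at most $s$ span a subcomplex $C^s(X)$ of $C(X)$.
Any map of sets $f$ induces a chain map $f_*$.
\emph{All chain maps are assumed to preserve the augmentation.}
A reduced cycle is a cycle of positive degree or a $0$-chain of augmentation zero.
A reduced cycle $z$ is the boundary of the cone $x*z$, obtained by prefixing a point $x$ to each simplex.

A graded homomorphism $\alpha:C(X)\to C(X)$ of degree $0$ or $1$ is \emph{controlled}
if for all $q$ and $s$ there is $M<\infty$ such that, for each $q$-simplex $\tau$ of diameter at most $s$,
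we have $\|\alpha\tau\|\leq M$ and all vertices occurring in $\alpha\tau$ lie in $N(|\tau|,M)$.
Our two conditions are as follows:

\begin{enumerate}
\item[(S)]
There are a controlled chain map $\rho:C(X)\to C(X)$ and numbers $t_0\leq t_1\leq\cdots$
such that $\rho(C_q(X))\subset C_q^{t_q}(X)$ for every $q$.
\item[(D)${}_n$]
There is a controlled chain map $C(X)\to C(X)$ which is zero in all degrees greater than $n$.
\end{enumerate}

These are versions, with bounds on norms, of uniform acyclicity and of coarse cohomological dimension;
compare \cite{KK} and \cite{Ma}.

\subsection{Spaces with property (S)}

\begin{proposition}\label{groups}
Every group $G$ of type $\FP$ has property {\rm (S)}.
\end{proposition}

\begin{proof}
The complex $C(G)$ is the standard free $\ZZ G$-resolution of $\ZZ$.
Let $P$ be a resolution by finitely generated free modules,
and let $\rho$ be a composite of equivariant chain maps $C(G)\to P\to C(G)$.
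The image of $P_q$ is spanned by the translates of finitely many chains,
so it lies in $C_q^{t_q}(G)$ for some $t_q$.
For each $q$ and $s$ there are only finitely many orbits of $q$-simplices of diameter at most $s$.
Since $\rho$ is equivariant, it is controlled.
\end{proof}

\begin{proposition}
CAT(0) spaces and geodesic Gromov hyperbolic spaces have property {\rm (S)}.
\end{proposition}

\begin{proof}
Given a base point $o$ and $i\in\NN$, let $c_i(x)$ be the point
at distance $\min\{i,d(o,x)\}$ from $o$ on a chosen geodesic from $o$ to $x$.
In either kind of space there is $\lambda\geq1$, independent of $o$, such that
$d(c_ix,c_jy)\leq\lambda(d(x,y)+1)$ whenever $|i-j|\leq1$.

Put $t_0=0$ and $t_q=\lambda(t_{q-1}+1)$, and let $\rho$ be the identity in degree $0$.
Suppose $\rho$ is defined below degree $q$, and let $\tau$ be a $q$-simplex of diameter at most $s$ with first vertex $o$.
The reduced cycle $z=\rho\partial\tau$ lies in $C^{t_{q-1}}(X)$.
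Its norm and the distances from $o$ to its vertices are bounded by an integer $M$ depending only on $q$ and $s$.
Let $P_i$ be the prism homotopy from $(c_i)_*$ to $(c_{i+1})_*$, and set
$$\rho\tau=o*(c_0)_*z+\sum_{i<M}P_iz .$$
Then $\partial\rho\tau=z$, $\rho\tau\in C^{t_q}(X)$, and $\|\rho\tau\|\leq(1+qM)M$.
All vertices of $\rho\tau$ are within $M$ of $o$.
\end{proof}

\subsection{Spaces with property (D)${}_n$}

\begin{lemma}\label{homotopy}
If $X$ has property {\rm (D)}${}_n$, then there is a controlled homomorphism $h$ of degree $1$ such that
\begin{equation}\label{contract}
c=\partial hc+h\partial c\quad\text{for every chain $c$ of degree greater than $n$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be a chain map as in (D)${}_n$.
Define $h$ inductively by $h\tau=x_0*(\tau-\alpha\tau-h\partial\tau)$,
where $x_0$ is the first vertex of $\tau$ and the last term is omitted in degree $0$.
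By induction on the degree, the chain in parentheses is a reduced cycle, $h$ is controlled,
and $\id-\alpha=\partial h+h\partial$.
\end{proof}

\begin{proposition}\label{lattice}
If $X$ has property {\rm (D)}${}_n$, then $\ZZ^{n+1}$ does not coarsely embed in $X$.
\end{proposition}

\begin{proof}
Put $m=n+1$ and suppose $f:\ZZ^m\to X$ is a coarse embedding.
Choose $\pi:X\to\ZZ^m$ with $d(x,f\pi x)\leq d(x,f(\ZZ^m))+1$.
If $\alpha$ is as in (D)${}_n$, then $\pi_*\alpha f_*$ is controlled.
Hence $\ZZ^m$ has property (D)${}_n$, and Lemma \ref{homotopy} gives $h$ on $C(\ZZ^m)$.

Define $\omega:C_m(\ZZ^m)\to\ZZ$ by $\omega(x_0,\ldots,x_m)=\det(x_1-x_0,\ldots,x_m-x_0)$.
Then $\omega\partial=0$.
Let $c_L$ be the fundamental chain of the standard triangulation of $[0,L]^m$,
with the vertices of each simplex in increasing order.
We have $\omega(c_L)=m!\,L^m$, while $\partial c_L$ consists of $O(L^{m-1})$ simplices of bounded diameter.
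By (\ref{contract}) and the control of $h$,
$$m!\,L^m=\omega(c_L)=\omega(h\partial c_L)=O(L^{m-1}),$$
which is false for large $L$.
\end{proof}

\section{$d$-chain structure for a cover}

For a set $S$, let $\Lambda(S)$ be the oriented chain complex of the full simplex with vertex set $S$.
Once $S$ is linearly ordered, $\Lambda_q(S)$ has a basis of exterior products
$U_0\wedge\cdots\wedge U_q$ with $U_0<\cdots<U_q$.
Note that
\begin{equation}\label{vanish}
\Lambda_q(S)=0\quad\text{if $S$ has at most $q$ elements.}
\end{equation}
If $z\in\Lambda(S)$ is a reduced cycle and $U\in S$, then $\partial(U\wedge z)=z$ and $\|U\wedge z\|\leq\|z\|$.

\begin{definition}\rm
Let $\U$ be a cover of $X$, possibly by unbounded sets, let $d\in\NN$,
and let $D:[0,\infty)\to[0,\infty)$ be a function.
A \emph{$d$-chain structure for $\U$ with control $D$} is a chain map $\varphi:C(X)\to\Lambda(\U)$ such that:
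\begin{enumerate}
\item $\varphi$ is zero in all degrees greater than $d$;
\item if $\tau$ is a simplex of diameter at most $s$, then $\|\varphi\tau\|\leq D(s)$,
and every member of $\U$ occurring in $\varphi\tau$ meets $N(|\tau|,D(s))$.
\end{enumerate}
\end{definition}

\begin{example}\label{start}\rm
The augmentation is a $0$-chain structure for the cover $\{X\}$, with constant control $1$.
\end{example}

\begin{lemma}\label{finish}
If a uniformly bounded cover $\U$ of $X$ has a $d$-chain structure, then $X$ has property {\rm (D)}${}_d$.
\end{lemma}

\begin{proof}
Order $\U$ and choose a point $x_U$ in each $U\in\U$.
Sending the basis element $U_0\wedge\cdots\wedge U_q$ to $(x_{U_0},\ldots,x_{U_q})$
defines a chain map $\Lambda(\U)\to C(X)$.
Its composite with the chain structure is controlled and vanishes above degree $d$.
\end{proof}

The next theorem is the central step of the paper.
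It matters that $R$, $d'$, and $D'$ do not depend on the cover.

\begin{theorem}\label{step}
Let $X$ have property {\rm (S)}.
For all $d\in\NN$, $m\geq1$, and every function $D$,
there are $R<\infty$, $d'\in\NN$, and a function $D'$ with the following property.
Suppose a cover $\U$ of $X$ has a $d$-chain structure with control $D$,
and each $U\in\U$ is the union of a family $\W_U$ with $R\hmul(\W_U)\leq m$.
Then the cover $\W=\bigsqcup_{U\in\U}\W_U$ has a $d'$-chain structure with control $D'$.
\end{theorem}

\begin{proof}
Let $\rho$ and $t_0\leq t_1\leq\cdots$ be as in (S), and put
$$d'=m(d+1)-1,\qquad t=t_{d'+1},\qquad a=D(t)+t,\qquad R=2a+t .$$
Let $\varphi$ be the chain structure for $\U$.
Consider the basis elements
$$e=(U_0\wedge\cdots\wedge U_p)\otimes\tau$$
of $\Lambda(\U)\otimes C^t(X)$ such that $p\leq d$ and every $U_i$ meets $N(\{x\},a)$ for every $x\in|\tau|$.
These conditions pass to faces, so such elements span a subcomplex $K$.
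We construct chain maps $\psi:C^t(X)\to K$ and $\theta:K\to\Lambda(\W)$.

The first is the Alexander--Whitney diagonal followed by $\varphi\otimes\id$:
$$\psi(x_0,\ldots,x_q)=\sum_{p=0}^q\varphi(x_0,\ldots,x_p)\otimes(x_p,\ldots,x_q).$$
Only terms with $p\leq d$ are nonzero.
A member of $\U$ occurring in $\varphi(x_0,\ldots,x_p)$ has a point within $D(t)$ of some $x_i$,
and hence within $a$ of every $x_j$.
So $\psi$ takes values in $K$, and it sends each simplex to a chain of norm at most $(d+1)D(t)$.

For a basis element $e$ of $K$ as above, let
$$S(e)=\{W\in\W_{U_0}\sqcup\cdots\sqcup\W_{U_p}: W\cap N(|\tau|,a)\neq\emptyset\}.$$
This set is nonempty, since $U_0$ meets $N(|\tau|,a)$.
If $e'$ is a face of $e$, then $S(e')\subset S(e)$.
The diameter of $N(|\tau|,a)$ is at most $R$, so $S(e)$ has at most $m(p+1)\leq d'+1$ elements.
Choose $W_e\in S(e)$, and define inductively
$$\theta e=W_e\ \text{ if }\deg e=0,\qquad \theta e=W_e\wedge\theta\partial e\ \text{ if }\deg e>0.$$
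Then $\theta$ is a chain map and $\theta e\in\Lambda(S(e))$.
An element $e$ of degree $q$ has at most $q+2$ faces of degree $q-1$, so $\|\theta e\|\leq(q+2)!$.
By (\ref{vanish}), $\theta$ is zero in all degrees greater than $d'$.

In degrees at most $d'+1$ the map $\rho$ takes values in $C^t(X)$.
Define $\varphi'=\theta\psi\rho$ in these degrees, and $\varphi'=0$ in higher degrees.
The identity $\partial\varphi'=\varphi'\partial$ holds on chains of degree at most $d'+1$,
because $\theta$, $\psi$, and $\rho$ are chain maps.
On chains of higher degree both sides vanish, because $\varphi'$ is already zero in degree $d'+1$.
Thus $\varphi':C(X)\to\Lambda(\W)$ is a chain map vanishing above degree $d'$.

Finally, let $M(s)$ be a control constant of $\rho$ for simplices of diameter at most $s$ and degree at most $d'$.
For such a simplex $\tau$, every member of $\W$ occurring in $\varphi'\tau$ meets $N(|\tau|,M(s)+a)$, and
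$\|\varphi'\tau\|\leq(d'+2)!\,(d+1)D(t)M(s)$.
Let $D'(s)$ be the larger of these two bounds.
\end{proof}

\section{Finiteness theorem for straight finite decomposition complexity}

Iterating Theorem \ref{step} gives Theorems \ref{main-1} and \ref{main-2}.

\begin{theorem}\label{finiteness}
Let $X$ be a metric space with property {\rm (S)}.
If $X$ has straight FDC or weak FDC, then $X$ has property {\rm (D)}${}_n$ for some $n$.
\end{theorem}

\begin{proof}
Suppose first that $X$ has straight FDC.
Put $d_0=0$ and $D_0\equiv1$.
Given $d_{i-1}$ and $D_{i-1}$, let $R_i$, $d_i$, and $D_i$ be provided by Theorem \ref{step} with $m=2$.
Enlarging $R_i$ does not affect the conclusion of that theorem, so we may assume $R_1<R_2<\cdots$.
This whole sequence is fixed before any decomposition is chosen.

Take families $\Y_0,\ldots,\Y_\ell$ for this sequence as in the definition of straight FDC.
By Example \ref{start}, Theorem \ref{step}, and induction on $i$,
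some cover of $X$ by members of $\Y_i$ has a $d_i$-chain structure with control $D_i$.
Since $\Y_\ell$ is uniformly bounded, Lemma \ref{finish} gives (D)${}_{d_\ell}$.

Now suppose that $X$ has weak FDC, and assume that (D)${}_n$ fails for every $n$.
Let $\mathfrak C$ be the class of families $\Y$ such that no cover of $X$ by members of $\Y$
has a $d$-chain structure for any $d$.
By Lemma \ref{finish}, $\mathfrak C$ contains the uniformly bounded families.

Suppose $m$ is fixed and, for every $r$, $\Y$ is $(m,r)$-decomposable over a family $\Z_r\in\mathfrak C$.
If a cover by members of $\Y$ had a chain structure,
Theorem \ref{step} would give a number $R$ and a chain structure for a cover by members of $\Z_R$.
This is impossible, so $\Y\in\mathfrak C$.
It follows that $\mathfrak W\subset\mathfrak C$.
Hence $\{X\}\in\mathfrak C$, contrary to Example \ref{start}.
\end{proof}

Together with Propositions \ref{groups} and \ref{lattice}, this proves Theorem \ref{main-1}.
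The next corollary contains Theorem \ref{main-2}.

\begin{corollary}
Let $G$ be a group of type $\FP$ containing $\ZZ^n$ for every $n$, such as Thompson's group $F$.
Then no metric space in which $G$ coarsely embeds has FDC, weak FDC, straight FDC, or asymptotic property C.
This applies to every countable group containing $F$, and in particular to Thompson's groups $T$ and $V$.
\end{corollary}

\begin{proof}
Any of the four properties would pass to $G$ and would imply that $G$ has weak or straight FDC.
Subgroups are coarsely embedded, so this contradicts Theorem \ref{main-1}.
The group $F$ is of type $\FP$ by \cite{BG},
and $n$ nontrivial elements of $F$ supported in disjoint intervals generate $\ZZ^n$.
\end{proof}

Let $B(G,\ZZ)$ be the $\ZZ G$-module of bounded functions $G\to\ZZ$.
For hierarchically decomposable groups of type $\FP$ it has finite projective dimension \cite{CK}.
We obtain the same conclusion from a metric hypothesis.

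\begin{corollary}
Let $G$ be a group of type $\FP$ with straight FDC or weak FDC.
Then $B(G,\ZZ)$ has finite projective dimension over $\ZZ G$.
Moreover, there is a common bound on $\cd H$ for the subgroups $H\leq G$ with $\cd H<\infty$,
and $H^i(G;\ZZ G)\neq0$ for some $i$.
\end{corollary}

\begin{proof}
By Theorem \ref{main-1}, $G$ has property (D)${}_n$ for some $n$. Let $h$ be as in Lemma \ref{homotopy}.
The group $B=B(G,\ZZ)$ is free abelian \cite{No}, so $B\otimes C(G)$ is a free $\ZZ G$-resolution of $B$.
Its elements are the functions $c:G\to C(G)$ with finitely many values,
and the action is $(gc)(x)=g\cdot c(xg)$.
Put
$$(\tilde hc)(x)=x^{-1}\cdot h(x\cdot c(x)).$$
This function has finitely many values, since $h$ is controlled and balls in $G$ are finite.
The map $\tilde h$ is equivariant, and $\id=\partial\tilde h+\tilde h\partial$ in degrees greater than $n$.
So $\Ext^{n+1}_{\ZZ G}(B,-)=0$, and the projective dimension of $B$ is at most $n$.

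Let $H\leq G$ have $\cd H=m<\infty$, and choose $M$ with $H^m(H;M)\neq0$.
Evaluation at the constant function $1$ is a surjection $\Hom_\ZZ(B,M)\to M$ of $\ZZ H$-modules.
Hence $\Ext^m_{\ZZ H}(B,M)=H^m(H;\Hom_\ZZ(B,M))$ maps onto $H^m(H;M)$, and $m\leq n$.

Finally, suppose $H^*(G;\ZZ G)=0$.
As $G$ is of type $\FP$, its cohomology commutes with direct sums.
It therefore vanishes on projective modules, and hence on all modules of finite projective dimension.
This contradicts $H^0(G;B)=\ZZ$.
\end{proof}

\section{Finiteness theorem for weak finite decomposition complexity}

It remains to pass from (D)${}_n$ to the asymptotic dimension.
We lower the multiplicity of a cover by one at a time.
The first lemma shows that the obstruction to doing so is the coboundary of a bounded integral cochain.

For a cover $\V$ of a set $Y\subset X$ and a simplex $\tau$ of $Y$,
let $S_a(\tau)$ be the set of members of $\V$ that meet $N(|\tau|,a)$.
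A map $f:Y\to\V$ induces the chain map $f_*(y_0,\ldots,y_q)=f(y_0)\wedge\cdots\wedge f(y_q)$.

\begin{lemma}\label{primitive}
Let $X$ have property {\rm (D)}${}_n$, and let $k\geq n+2$.
For every $s>0$ there are $a,\delta>0$ with the following property.
Let $\V$ be a cover of a set $Y\subset X$ such that $(2a+s)\hmul(\V)\leq k+1$
and $\V$ admits a $\delta$-Lipschitz partition of unity.
Let $f:Y\to\V$ satisfy $y\in f(y)$ for all $y$.
Then there is a homomorphism $\beta:C^s_{k-1}(Y)\to\Lambda_k(\V)$ such that:
\begin{enumerate}
\item $\beta\partial=f_*$ on $C^s_k(Y)$;
\item $\beta\tau\in\Lambda(S_a(\tau))$ and $\|\beta\tau\|\leq2k+1$ for every simplex $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a retraction $\pi:X\to Y$ with $d(x,\pi x)\leq d(x,Y)+1$.
Composing the map of Lemma \ref{homotopy} with $\pi_*$ gives $h:C(Y)\to C(Y)$
which satisfies (\ref{contract}) and whose control does not depend on $Y$.
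So there is a function $M(s)\geq s$, independent of $Y$, with the following property:
if $\tau$ has degree at most $k$ and diameter at most $s$, then $\|h\tau\|\leq M(s)$,
and the vertices of $\tau$ and $h\tau$ together form a set of diameter at most $M(s)$.
Put
$$s_1=M(s),\qquad s_2=M(s_1),\qquad a=s_1+s_2,\qquad \delta=s_2^{-2}.$$

Regard the partition of unity $u$ as a map into $\Lambda_0(\V)\otimes\RR$, and define
\begin{align*}
u_*(y_0,\ldots,y_q)&=u(y_0)\wedge\cdots\wedge u(y_q),\\
P(y_0,\ldots,y_q)&=\sum_{i=0}^q(-1)^i\,u(y_0)\wedge\cdots\wedge u(y_i)\wedge f(y_i)\wedge\cdots\wedge f(y_q).
\end{align*}
Then $u_*$ is a chain map and $f_*-u_*=\partial P+P\partial$.
The chains $f_*\tau$, $u_*\tau$, and $P\tau$ involve only members of $\V$ that meet $|\tau|$.
There are at most $k+1$ of these when $\tau$ has diameter at most $s_2$.
By (\ref{vanish}), $f_*$ and $u_*$ vanish on $C^{s_2}_{k+1}(Y)$, and $P$ vanishes on $C^{s_2}_k(Y)$. Therefore
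\begin{equation}\label{cocycles}
f_*\partial=u_*\partial=0\ \text{ on }C^{s_2}_{k+1}(Y),\qquad f_*-u_*=P\partial\ \text{ on }C^{s_2}_k(Y).
\end{equation}

On $C^{s_1}_{k-1}(Y)$ define $\beta_0=f_*h$ and $b=P+u_*h$.
By (\ref{contract}) and (\ref{cocycles}), we have $f_*=f_*h\partial$ and $u_*=u_*h\partial$ on $C^{s_1}_k(Y)$, and so
\begin{equation}\label{two}
\beta_0\partial=f_*=b\partial\quad\text{on }C^{s_1}_k(Y).
\end{equation}
The map $\beta_0$ is integral, and we claim that $b$ is bounded.
For a $k$-simplex $\sigma=(y_0,\ldots,y_k)$ of diameter at most $s_2$,
the identity $u(y_0)\wedge u(y_1)=u(y_0)\wedge(u(y_1)-u(y_0))$ gives $\|u_*\sigma\|\leq\delta s_2$.
Hence $\|b\tau\|\leq k+s_2\cdot\delta s_2=k+1$ for every simplex $\tau$ in $C^{s_1}_{k-1}(Y)$.

Now put $w=(\beta_0-b)h$ on $C^s_{k-2}(Y)$.
Since $k-1>n$, equations (\ref{contract}) and (\ref{two}) give $\beta_0-b=w\partial$ on $C^s_{k-1}(Y)$.
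For a $(k-2)$-simplex $\nu$ of diameter at most $s$, the chain $w\nu$ lies in $\Lambda_k(S_a(\nu))\otimes\RR$.
The set $S_a(\nu)$ has at most $k+1$ elements, so this space has dimension at most one.
We can thus choose an integral chain $w'\nu\in\Lambda_k(S_a(\nu))$ with $\|w\nu-w'\nu\|\leq1$.
Define
$$\beta=\beta_0-w'\partial=b+(w-w')\partial .$$
The first expression shows that $\beta$ is integral, satisfies (1), and sends $\tau$ into $\Lambda(S_a(\tau))$.
The second gives $\|\beta\tau\|\leq(k+1)+k$.
\end{proof}

In the next lemma, points of a simplicial complex are regarded as probability vectors on its vertices.

\begin{lemma}\label{realize}
For every $k\geq2$ there is $\eta>0$ with the following property.
Let $K$ be a simplicial complex of dimension at most $k$, and let $f$ map its vertices to a set $\V$.
Suppose each simplex $\tau$ is given a set $S(\tau)\subset\V$ of at most $k+1$ elements,
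which contains the images of the vertices of $\tau$ and contains $S(\tau')$ for all faces $\tau'$ of $\tau$.
Let $\beta$ be a homomorphism from the oriented $(k-1)$-chains of $K$ to $\Lambda_k(\V)$ with
$\beta\partial=f_*$, $\beta\tau\in\Lambda(S(\tau))$, and $\|\beta\tau\|\leq2k+1$.
Then there is a map $g$ from $K$ to the probability vectors on $\V$ such that:
\begin{enumerate}
\item for $x\in\tau$, the vector $g(x)$ has at most $k$ nonzero coordinates, all in $S(\tau)$;
\item $\|g(x)-g(x')\|<1/k$ whenever $x$ and $x'$ lie in a common simplex and $\|x-x'\|\leq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma(\tau)$ be the $(k-1)$-skeleton of the geometric simplex on $S(\tau)$.
It is a $(k-1)$-sphere if $S(\tau)$ has $k+1$ elements, and a simplex otherwise.
We define compatible continuous maps $g:\tau\to\Sigma(\tau)$, which gives (1).

On simplices of dimension at most $k-2$, let $g$ be the affine extension of $f$.
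Do the same on each $(k-1)$-simplex $\tau$ with $\beta\tau=0$.
If $\beta\tau\neq0$, then $\Sigma(\tau)$ is a sphere and $\partial\beta\tau$ is a multiple of its fundamental cycle.
In this case alter the affine map in the interior of $\tau$ by adding a sphere map of the opposite degree.
In both cases $g$ carries $\tau$ to the cellular chain $f_*\tau-\partial\beta\tau$.
For a $k$-simplex $\sigma$, the map $g:\partial\sigma\to\Sigma(\sigma)$ then carries the fundamental cycle to
$$f_*\partial\sigma-\partial\beta\partial\sigma=\partial f_*\sigma-\partial f_*\sigma=0 .$$
So either it has degree zero or its target is contractible, and by Hopf's theorem it extends over $\sigma$.

To obtain (2), order $\V$ and the vertices of $K$ linearly.
For each $\tau$, use these orders to identify the vertex set of $\tau$ and the set $S(\tau)$ with initial segments of $\NN$.
Call the restriction of $(f,S,\beta)$ to $\tau$ and its faces, so expressed, the type of $\tau$.
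It determines the types of the faces.
Since $\beta$ is integral and bounded by $2k+1$, all types belong to a finite list depending only on $k$.
Make the choices above once for each type.
The restrictions of $g$ to simplices are then copies of finitely many uniformly continuous maps,
and this provides $\eta$.
\end{proof}

\begin{proposition}\label{gap}
Let $X$ have property {\rm (D)}${}_n$, and let $\Y$ be a family of subsets of $X$.
If $\asdim\Y<\infty$, then $\asdim\Y\leq n+1$.
\end{proposition}

\begin{proof}
It suffices to show that $\asdim\Y\leq k$ with $k\geq n+2$ implies $\asdim\Y\leq k-1$.
Fix $r>0$ and $Y\in\Y$. None of the constants below depends on $Y$.

Let $\eta$ be as in Lemma \ref{realize}.
By Proposition \ref{partition}, $Y$ has a cover $\U$ with $\mesh(\U)\leq B$ and $r\hmul(\U)\leq k+1$,
together with an $(\eta/r)$-Lipschitz partition of unity $p$.
Let $K$ be the complex with vertex set $\U$ whose simplices are the collections of members
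meeting a common set of diameter at most $r$. Then $\dim K\leq k$.
Order $\U$ and choose points $y_U\in U$.
Each simplex $\tau$ of $K$ gives a simplex $\iota\tau$ of $Y$ of diameter at most $s=2B+r$,
and $\iota$ is a chain map.

Let $a$ and $\delta$ be given by Lemma \ref{primitive} for this $s$.
By Proposition \ref{partition} there is a cover $\V$ of $Y$ as in that lemma, with $\mesh(\V)\leq B'$.
Take $f$ and $\beta$ from that lemma.
Apply Lemma \ref{realize} to the map $U\mapsto f(y_U)$, the sets $S(\tau)=S_a(\iota\tau)$, and the homomorphism $\beta\iota$.
With the resulting map $g$, define
$$W_V=\{y\in Y: g(p(y))_V\geq1/k\}\qquad(V\in\V).$$

These sets cover $Y$, since $g(p(y))$ is a probability vector with at most $k$ nonzero coordinates.
If $y\in W_V$, then $V\in S(\tau)$, where $\tau$ is the support of $p(y)$.
So $y\in N(V,a+B)$, and $W_V$ has diameter at most $B'+2(a+B)$.

Let $A\subset Y$ have diameter at most $r$, and fix $y\in A$.
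The set $p(A)$ lies in one simplex of $K$ and has diameter at most $\eta$.
If $A$ meets $W_V$, then $g(p(y))_V>0$ by Lemma \ref{realize} (2).
Hence $A$ meets at most $k$ of the sets $W_V$, which proves $\asdim\Y\leq k-1$.
\end{proof}

\begin{theorem}\label{collapse}
Let $X$ be a metric space with property {\rm (S)}.
If $X$ has weak FDC, then $\asdim X<\infty$.
\end{theorem}

\begin{proof}
By Theorem \ref{finiteness}, $X$ has property (D)${}_n$ for some $n$.
Let $\mathfrak C$ be the class of families $\Y$ with $\asdim\Y\leq n+1$.
It contains the uniformly bounded families.

Suppose $m$ is fixed and, for every $r$, $\Y$ is $(m,r)$-decomposable over a family $\Z_r\in\mathfrak C$.
The members of $\Z_r$ have covers of $r$-multiplicity at most $n+2$, with a common bound on the mesh.
These combine into covers of the members of $\Y$ with the same bound and with $r$-multiplicity at most $m(n+2)$.
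So $\asdim\Y<\infty$, and Proposition \ref{gap} gives $\Y\in\mathfrak C$.
Thus $\mathfrak W\subset\mathfrak C$, and $\asdim X\leq n+1$.
\end{proof}

Since finite asymptotic dimension implies FDC, and FDC implies weak FDC, Theorem \ref{main-3} follows.

\begin{corollary}
If a group of type $\FP$ coarsely embeds in a countable linear group
or in a countable elementary amenable group, then its asymptotic dimension is finite.
In particular, $F$ has no such embedding.
\end{corollary}

\begin{proof}
The target groups have FDC by \cite{GTY1, GTY2}, so Theorem \ref{main-3} applies.
\end{proof}

\begin{corollary}
Let $G$ be a group of type $\FP$ with FDC, and let $f:G\to Y$ be a coarse, coarsely surjective map.
Suppose there is $m$ such that for every $r$ the preimages of the sets of diameter at most $r$
are unions of $m$ sets of uniformly bounded diameter. Then $Y$ has FDC.
\end{corollary}

\begin{proof}
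The dimension-raising theorem of \cite{MV} gives $\asdim Y\leq(\asdim G+1)m-1$,
and this is finite by Theorem \ref{main-3}.
\end{proof}

\begin{example}\rm
In Theorems \ref{main-1} and \ref{main-3}, type $\FP$ cannot be replaced by finite presentability.
G. Baumslag \cite{Ba} constructed a finitely presented metabelian group
whose derived subgroup is free abelian of infinite rank.
This group has FDC and contains $\ZZ^n$ for every $n$.
\end{example}

\begin{remark}\rm
We do not know whether weak FDC can be replaced by straight FDC in Theorem \ref{collapse}.
Theorem \ref{main-2} does not decide whether $F$ has property A.
It shows that property A for $F$ cannot be deduced from any of the four decomposition properties.
\end{remark}

\end{document}
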